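# The Euclidean algorithm is Gaussian for every fixed denominator

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kim, Lee and Lim proved that the cost of the Euclidean algorithm in a Euclidean imaginary quadratic field is asymptotically Gaussian when the numerator and the denominator are both random. We remove the average over denominators. The Gaussian law holds for every single large denominator, with an explicit rate and an asymptotic formula for the variance. The proof also works over $\mathbb Q$, where it answers a question of Aistleitner, Borda and Hauke.

## 1. Introduction

Let $K$ be $\mathbb Q$ or $\mathbb Q(\sqrt{-d})$ with $d\in\{1,2,3,7,11\}$, and let $\mathcal O$ be its ring of integers. Put $D=[K:\mathbb Q]$, $Nq=|q|^D$ and $\varphi(q)=\#(\mathcal O/q)^\times$.

If $K=\mathbb Q$, let $I=[0,1)$. Otherwise let $I$ be the half-open Voronoi cell of $0$ in $\mathcal O$, called $I_d'$ in [KLL, Definition 2.1]. Define $[z]\in\mathcal O$ by $z-[z]\in I$, and put $Tx=1/x-[1/x]$ for $x\in I\setminus\{0\}$. The digits of $x$ are $\alpha_j=[1/T^{j-1}x]$. A point $x\in I\cap K$ reaches $0$ after $\ell=\ell(x)$ steps. For a digit cost $c:\mathcal O\to\mathbb R$, its total cost is
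$$S(x)=\sum_{j=1}^{\ell(x)}c(\alpha_j).$$
Let $\psi$ be the invariant probability density of $T$, and put
$$\chi=\int_I\log\frac1{|x|}\,\psi(x)\,dx,\qquad \mu=\frac1\chi\int_Ic([1/x])\,\psi(x)\,dx.$$
Let $\mathbb P_q$ be the uniform measure on $\Sigma_q=\{a/q\in I:(a,q)=1\}$, and let $\Phi$ be the standard normal distribution function.

### Previous results

On average over all denominators up to a bound, the Gaussian law over $\mathbb Q$ is due to Hensley [H] for $c=1$ and to Baladi and Vallée [BV] for costs of logarithmic growth. Kim, Lee and Lim [KLL, Theorem B] proved it in the five imaginary fields for bounded costs. Faster-growing costs were treated by Bettin and Drappeau [BD] over $\mathbb Q$, and by Bordignon and Minelli [BM] for elliptic Dedekind sums. All these theorems average over the denominator.

For a fixed denominator over $\mathbb Q$, the mean length goes back to Heilbronn, and Bykovskii [By] gave an upper bound for the variance. Laws of large numbers and concentration estimates appear in [ABH, DKMS]. The central limit theorem is stated as open in [ABH, §1]. In the imaginary case, [KLL, §8] describes the problem for fractions of fixed height as "extremely difficult", with no result in the literature.

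### New results

**Theorem 1.** *Suppose that $|c(\alpha)|\ll\log(2+|\alpha|)$ and $\mu\ne0$. If $K$ is imaginary, suppose also that $c(\pm u^2\alpha)=c(\alpha)$ for all units $u$. Then there is $\sigma>0$ such that, for **every** $q\in\mathcal O$ with $|q|\ge2$,*
$$\sup_{y\in\mathbb R}\left|\mathbb P_q\left(\frac{S-\mu\log|q|}{\sigma\sqrt{\log|q|}}\le y\right)-\Phi(y)\right|\ll(\log|q|)^{-1/200}.$$
*Moreover,*
$$\mathbb E_qS=\mu\log|q|+O\big((\log|q|)^{1/2-1/200}\big),\qquad \operatorname{Var}_qS=\sigma^2\log|q|+O\big((\log|q|)^{1-1/200}\big).$$
*The constants depend only on $K$ and $c$.*

The condition $\mu\ne0$ holds if $c\ge0$ and $c([1/x])$ is not almost everywhere zero. For $d\ne3$, the symmetry condition says only that $c$ is even. The theorem therefore covers the number of steps, the number of digits of a given norm (when these have positive frequency), and the unbounded cost $\log|\alpha|$. It applies in particular to prime denominators. It also settles the fixed-height problem of [KLL] for these costs, since the set of fractions of a given height is a disjoint union of sets $\Sigma_q$ with the same $|q|$.

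The averaged theorems have better error terms and need no symmetry condition. We do not obtain these two features for a fixed denominator, and we have not optimised the exponent $1/200$.

The arithmetic input is the following. Identify $\mathcal O$ with $\mathbb Z^D$ by a basis, and let $[H]=\{-H,\dots,H\}^D$. For $F:\mathcal O/q\to\mathbb C$, put $F_H(a)=\mathbb E_{h\in[H]}F(a+h)$ and $\|F\|^2=\sum_a|F(a)|^2$. Write $\bar a$ for the inverse of $a$ modulo $q$.

**Theorem 2.** *For every nonzero $q\in\mathcal O$, every integer $H\ge\exp((\log Nq)^{0.988})$ and all $F,G:\mathcal O/q\to\mathbb C$,*
$$\sum_{a\in(\mathcal O/q)^\times}F_H(a)G_H(\bar a)=\varphi(q)\,\mathbb EF\,\mathbb EG+O\Big(e^{-(\log Nq)^{1/10}}\|F\|\,\|G\|\Big).$$

### Method

The first half of the expansion of $a/q$ is governed by the approximate position of $a/q$, and the second half by that of $\bar a/q$. Theorem 2 makes the two halves independent. The law of $S$ then depends, up to a small error, only on the rough size of $q$, so it can be identified by averaging.

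Over $\mathbb Z$, this splitting was combined with expansion in $\mathrm{SL}_2(\mathbb Z/q)$ in work on Zaremba's conjecture [MMS, Sh, Z]. Those papers obtain power-saving relatives of Theorem 2 from product theorems. We need all moduli in $\mathcal O$ and $H=|q|^{o(1)}$, and we give a different, elementary proof. It combines the multiplicity argument of Sarnak and Xue [SX] with an amplification by diagonal matrices. Traces on $\mathrm{SL}_2(\mathbb Z/q)$, with a different amplifier, are also used by Pascadi [P]. Our use of large digits to synchronise two expansions is related to the markable geodesics of [LV].

## 2. Proof of Theorem 2

### 2.1. Setup

Put $u(x)=\left(\begin{smallmatrix}1&x\\0&1\end{smallmatrix}\right)$ and $v(x)=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. These matrices generate $G_q=\mathrm{SL}_2(\mathcal O/q)$, and $|G_q|\asymp Nq^3$. Representations are unitary and finite-dimensional. A representation of $G_q$ has *level* $q$ if it is irreducible and does not factor through $G_{q_1}$ for a proper divisor $q_1$ of $q$. Prime factors are counted with multiplicity.

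Let $m$ be a positive integer coprime to $q$. For a representation $\pi$, define the self-adjoint contractions
$$P=P_{m,H}=\mathbb E_{h\in[H]}\pi(u(mh)),\qquad Q=Q_{m,H}=\mathbb E_{h\in[H]}\pi(v(mh)).$$
Let $E_U$ and $E_V$ be the projections onto the vectors fixed by all $u(x)$ and by all $v(x)$, respectively.

A vector $f$ has *$u$-weight* $\theta\in(\frac1{Nq}\mathbb Z/\mathbb Z)^D$ if $\pi(u(mh))f=e^{2\pi i h\cdot\theta}f$ for all $h$. Define $v$-weights likewise. Let $\|\theta\|$ be the sup-distance from $\theta$ to $\mathbb Z^D$. On vectors of $u$-weight $\theta$, the operator $P$ is a scalar $\beta_H(\theta)$ with
$$|\beta_H(\theta)|\le(H\|\theta\|)^{-1},\qquad |1-\beta_H(\theta)|\ll H\|\theta\|.\tag{1}$$

Let $\nu=\nu_{m,H}$ be the law of $u(mh_1)v(mh_2)v(mh_3)u(mh_4)$, with the $h_i$ independent and uniform in $[H]$. It is symmetric, and $\pi(\nu)=PQ^2P\ge0$. Write $\nu_q^k$ for its $k$-fold convolution on $G_q$. Fourier inversion gives
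$$\sum_{\pi\text{ irreducible}}\dim\pi\cdot\operatorname{tr}\pi(\nu)^k=|G_q|\,\nu_q^k(1),\qquad \nu_q^k(g)\le\nu_q^k(1).\tag{2}$$

**Lemma 3.** *Let $\pi$ have level $q$, with $Nq>1$.*

*(a) $\dim\pi\ge Nq^{1-o(1)}$, and $\dim\pi\gg Nq$ if $q$ has at most three prime factors.*

*(b) $\|E_UE_V\|\le Nq^{-c_0}$ for a constant $c_0>0$.*

*Proof.* (a) Suppose $q=p^n$. The kernel of $G_{p^n}\to G_{p^{n-1}}$ is generated by conjugates of the matrices $u(p^{n-1}x)$. So the restriction of $\pi$ to $u(\mathcal O/q)$ contains a primitive additive character. Conjugation by diagonal matrices gives one such character for each square in $(\mathcal O/q)^\times$, and there are $\gg Nq$ squares. In general, $\pi$ is a tensor product over the prime powers dividing $q$.

(b) The equation $u(x)v(y)u(z)v(w)=1$ forces $w=-y$, $z=-x$ and $xy=0$. It has at most $\tau(q)Nq$ solutions modulo $q$, where $\tau$ counts ideal divisors. Fourier inversion, as in (2), gives
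$$\dim\pi\cdot\|E_UE_V\|^4\le\dim\pi\cdot\operatorname{tr}(E_UE_V)^2\ll\tau(q).$$
With (a), this proves (b) for large $q$. For the finitely many remaining $q$, we have $\|E_UE_V\|<1$ because $\pi$ has no invariant vector. ∎

### 2.2. Collisions

**Lemma 4.** *There is a constant $C$ with the following property. Let $m\ge2$, let $n\ge3$ be odd, and suppose $H=\lceil|q|^{1/n}\rceil\ge(Cm)^{4n}$. Then $\nu=\nu_{m,H}$ satisfies*
$$\nu_q^{n-1}(1)\ll(2n)!/Nq.$$

*Proof.* We must bound $\mathbb P(g\equiv g'\bmod q)$, where $g,g'\in\mathrm{SL}_2(\mathcal O)$ are independent with law $\nu^{*(n-1)/2}$. Each is an alternating word $u(x_1)v(x_2)\cdots u(x_n)$. The letters $x_i\in m\mathcal O$ are independent, and each takes any given value with probability at most $\beta=H^{-D}$. Note that $\beta^n\le1/Nq$. Since $m\ge2$, the ping-pong lemma shows that $u(m\mathcal O)$ and $v(m\mathcal O)$ generate their free product.

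*The case $g=g'$.* A nonempty alternating word equal to $1$ has a zero letter. Deleting this letter, and merging its neighbours if it has two, shortens the word by one or two and preserves our hypotheses on the letters. By induction, a word of length $l$ equals $1$ with probability at most $l!\,\beta^{\lceil l/2\rceil}$. The word $g^{-1}g'$ has length $2n-1$, so $\mathbb P(g=g')\le(2n)!\,\beta^n$.

*The case $g'=g+qY$ with $Y\ne0$.* For suitable $C$, all our words have norm at most $(CmH/2)^n\le(Cm)^n|q|$. Words with a zero letter have norm at most $(Cm)^n|q|/H<|q|/2$. So one of $g,g'$ has no zero letter, and by symmetry we may assume it is $g'$. There are $O((Cm)^{4Dn})=O(1/\beta)$ possible matrices $Y$.

Fix $Y$. Comparing determinants gives
$$\operatorname{tr}(\operatorname{adj}(g)Y)+q\det Y=0.$$
The left side has degree at most one in each letter of $g$. It is a nonzero polynomial, because the products $u(x)v(y)u(z)$ are Zariski dense in $\mathrm{SL}_2$, which lies in no affine hyperplane. It therefore vanishes with probability at most $n\beta$, by induction on the number of variables.

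Given $g$ and $Y$, freeness determines all letters of $g'$, and this has probability at most $\beta^n$. Summing over $Y$ gives $O(n\beta^n)$. ∎

### 2.3. Amplification

The next lemma turns a moderate bound for a trace into a strong bound for a norm.

**Lemma 5.** *Let $L$ be large, $\log Nq\le L$, and let $s$ be an integer with $1\le s\le L$ and $H^{1/2}>2L^{6s}$. Given $\pi$ and $m$, there is an integer $M\in[2,L^{6s}]$, coprime to $q$, such that for all positive integers $H',k$,*
$$\|P_{m,H}Q_{m,H}\|\le\|E_UE_V\|+2\Big((7/8)^{s/2}\operatorname{tr}\pi(\nu_{mM,H'})^k\Big)^{1/(2k)}+O(M^2H'H^{-1/2}).$$

*Proof.* Write
$$PQ=(1-E_U)PQ+E_UQ(1-E_V)+E_UE_V.$$
Conjugation by $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ exchanges $P$ with $Q$ and $E_U$ with $E_V$. So the second term has norm $\|(1-E_U)PE_V\|$. This is at most the norm of the first term, because $QE_V=E_V$.

Let $E$ project onto the $u$-weights with $0<\|\theta\|\le H^{-1/2}$, and $E'$ onto the $v$-weights with $\|\theta\|\le H^{-1/2}$. Put $\lambda=\|EE'\|$. By (1),
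$$\|PQ\|\le\|E_UE_V\|+2\lambda+4H^{-1/2}.$$
We may assume $\lambda>0$. Choose unit vectors $f=Ef$ and $g=E'g$ with $\langle f,g\rangle=\lambda$.

Take $s$ disjoint sets, each consisting of $\lceil4L\rceil$ rational primes below $L^3$ that do not divide $Nq$. Choose $p_i$ from the $i$-th set, uniformly and independently, and put $M=(p_1\cdots p_s)^2$. For each of the $2^s$ divisors $r$ of $p_1\cdots p_s$, let $f_r,g_r$ be the images of $f,g$ under $\pi(\operatorname{diag}(r^{-1},r))$. Then $\langle f_r,g_r\rangle=\lambda$.

This diagonal matrix multiplies $u$-weights by $r^2$ and $v$-weights by $r^{-2}$. Passing from $m$ to $mM$ multiplies all weights by $M$. Both $Mr^2$ and $M/r^2$ are integers at most $M^2$. So by (1), the operators $P'=P_{mM,H'}$ and $Q'=Q_{mM,H'}$ move $f_r$ and $g_r$, respectively, by $O(M^2H'H^{-1/2})$. Hence
$$\|Q'P'f_r\|\ge\lambda':=\max\big(0,\lambda-O(M^2H'H^{-1/2})\big).$$
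Put $A=P'Q'^2P'$ and let $\Gamma=(\langle f_r,f_{r'}\rangle)$ be the Gram matrix. Jensen's inequality gives $\langle A^kf_r,f_r\rangle\ge\lambda'^{2k}$. Summing over $r$, we obtain
$$2^s\lambda'^{2k}\le\|\Gamma\|\operatorname{tr}A^k.\tag{3}$$

It remains to bound $\|\Gamma\|$. Write the weights of $f$ as $\xi/Nq$, with $\xi\in\mathbb Z^D$ and $0<|\xi|_\infty\le Nq\,H^{-1/2}$. Let $f^\xi$ be the corresponding components. Since $2M<H^{1/2}$, a congruence $r^2\xi\equiv r'^2\xi'\pmod{Nq}$ is an equality. It then forces $r'/(r,r')$ to divide $\xi$. Thus
$$|\langle f_r,f_{r'}\rangle|^2\le\sum_{\xi:\ r'/(r,r')\,\mid\,\xi}\|f^\xi\|^2.$$
Each $\xi$ is divisible by at most $2L$ primes, so $\mathbb P(p_i\mid\xi)\le1/2$. Therefore
$$\mathbb E\sum_{r,r'}|\langle f_r,f_{r'}\rangle|^2\le\sum_{X,X'\subseteq\{1,\dots,s\}}2^{-|X'\setminus X|}=(7/2)^s.$$
Some choice of primes gives $\|\Gamma\|\le(7/2)^{s/2}$. Insert this in (3). ∎

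### 2.4. All levels

Let $L$ be large, and put
$$t=L^{1/80},\qquad s=\lfloor L/t^3\rfloor,\qquad H_0=\lceil e^{L/t}\rceil,\qquad H_j=H_0^{10^j}.$$

**Proposition 6.** *If $1<Nq\le e^L$, $H\ge H_3$ and $\pi$ has level $q$, then $\|P_{1,H}Q_{1,H}\|\le Nq^{-1/t^{70}}$.*

*Proof.* All moduli below have norm at most $e^L$. Call $q$ *$k$-mixing* for $\nu$ if $\|\pi(\nu)\|^k\le Nq^{-5}$ for all $\pi$ of level $q$. If all non-unit divisors of $q'$ are $k$-mixing, then (2) gives
$$\max_g\nu_{q'}^k(g)\ll|G_{q'}|^{-1}\sum_{q_1\mid q'}Nq_1^{-2}\ll Nq'^{-3}.\tag{4}$$

**Small moduli.** Let $|q|\le H_0$ and $H\ge H_1$. Nonzero weights satisfy $\|\theta\|\ge1/Nq$. By (1) and Lemma 3,
$$\|PQ\|\le Nq^{-c_0}+2Nq/H.$$
So $q$ is $O(1)$-mixing for $\nu_{m,H}$, for every $m$ coprime to $q$.

**At most three prime factors.** We prove the following for $j=1,2,3$ in turn.

> There is $k_j\asymp t^{1+3j}$ such that every $q$ with at most $j$ prime factors is $k_j$-mixing for $\nu_{m,H}$, whenever $H\ge H_j$ and $m\le L^{6s(3-j)}$ is coprime to $q$.

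We may assume that $|q|>H_0$ and that $q$ has exactly $j$ prime factors. Let $\pi$ have level $q$, and take $M$ from Lemma 5. It suffices to find $H'\le H_{j-1}$ and $k\ll t^{3j-2}$ such that $\nu=\nu_{mM,H'}$ satisfies
$$\operatorname{tr}\pi(\nu)^k\le e^{o(s)}.\tag{5}$$
Indeed, $M^2\le H_0$, so Lemmas 3 and 5 then give $\|P_{m,H}Q_{m,H}\|\le\exp(-c_1L/t^{1+3j})$ with $c_1>0$. This is the claim.

As $\pi(\nu)\ge0$ in every representation, in (5) we may replace $\pi$ by an irreducible representation $\tilde\pi$ of $\mathrm{GL}_2(\mathcal O/q)$ whose restriction contains $\pi$. We use the character table of $\mathrm{GL}_2(\mathcal O/p)$: irreducible characters have modulus at most $Np+1$ on scalars and at most $2$ elsewhere.

*Case $j=1$.* Let $n\ge3$ be the least odd integer with $|q|^{1/n}\le H_0$. Put $H'=\lceil|q|^{1/n}\rceil$ and $k=n-1$. Then $n\ll t$ and $H_0^{1/3}\le H'\le H_0$. Also
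$$(CmM)^{4n}\le\exp\big(O(L\log L/t^2)\big)\le H'.$$
Lemma 4 gives $\operatorname{tr}\tilde\pi(\nu)^k\ll1+Nq\,\nu_q^k(1)\ll(2n)!=e^{o(s)}$.

For $j=2,3$, take $H'=H_{j-1}$ and $k=k_{j-1}$. By the previous case, (4) holds for every proper divisor $q'$ of $q$. We show that the trace in (5) is $O(1)$.

*Case $q=pp'$ with $p,p'$ coprime and $Np\ge Np'$.* The character of $\tilde\pi$ is a product of two characters. By (4), its mean modulus under $\nu_q^k$ is
$$\ll1+Np^{-2}+Np'^{-2}+Np\,Np'\,Np^{-3}\ll1.$$

*Case $q=p^2$.* The characters of the abelian normal subgroup $1+pM_2(\mathcal O/p^2)$ are indexed by $\xi\in M_2(\mathcal O/p)$, through the trace pairing. By Clifford's theorem, those occurring in $\tilde\pi$ form one conjugacy class $\mathcal C$, and the stabiliser of $\xi\in\mathcal C$ acts irreducibly on the $\xi$-eigenspace.

Since $\pi$ has level $p^2$, the matrix $\xi$ is not scalar. Its stabiliser is therefore generated by $1+pM_2$, which acts on the eigenspace by scalars, and by the units of the commutative ring $(\mathcal O/p^2)[\tilde\xi]$, where $\tilde\xi$ lifts $\xi$. So each eigenspace is a line. Hence $|\operatorname{tr}\tilde\pi(g)|$ is at most the number of fixed points of $g$ on $\mathcal C$. The group $G_p$ has at most two orbits on $\mathcal C$. By (4) and Burnside's lemma, the mean number of fixed points is $O(1)$.

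*Case $j=3$.* Let $q'$ be the product of the two largest prime factors, so $Nq'\ge Nq^{2/3}$. By (2), (4) and Lemma 3,
$$\operatorname{tr}\pi(\nu)^k\le\frac{|G_q|\,\nu_{q'}^k(1)}{\dim\pi}\ll\frac{Nq^3}{Nq'^3\dim\pi}\ll1.\tag{6}$$

**General moduli.** Now take $\nu=\nu_{1,H}$. Suppose $|q|>H_0$ and $q$ has at least four prime factors $p_1,p_2,\dots$, in decreasing order of norm. Let $q'=p_1\cdots p_j$, with $j\ge3$ minimal subject to $Nq'\ge Nq^{0.7}$. Then either $j=3$, or
$$Nq'\le(Nq^{0.7})^{4/3}=Nq^{14/15}.$$
Suppose all non-unit divisors of $q'$ are $k$-mixing. The first two inequalities of (6) give $\|\pi(\nu)\|^k\le Nq^{-0.1+o(1)}\le Nq^{-1/12}$. So $q$ is $60k$-mixing.

By induction on $i$, every $q$ with $\log Nq\le(15/14)^iL/t$ is $60^ik_3$-mixing. Since $\log60/\log(15/14)<59.4$, every $q$ is $k$-mixing for some $k\le t^{70}$. Finally, $\|\pi(\nu)\|=\|PQ\|^2$. ∎

*Proof of Theorem 2.* We may assume that $L=\log Nq$ is large. By subtracting means and using the symmetry $a\leftrightarrow\bar a$, we may also assume $\mathbb EF=0$.

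Consider the permutation representation of $G_q$ on the projective line over $\mathcal O/q$. Put $f(a:1)=F(a)$ and $g(1:b)=\overline{G(b)}$, and extend both by zero. The sum to be estimated is $\langle Pf,Qg\rangle$, with $m=1$.

By Proposition 6, the constituents whose level has norm greater than $H_0$ contribute at most
$$e^{-L/t^{71}}\|F\|\|G\|=e^{-L^{9/80}}\|F\|\|G\|.$$
On a constituent of level $q_1$, nonzero weights have $\|\theta\|\ge1/Nq_1$. Also $E_Uf=0$. So by (1), the remaining constituents contribute at most $(H_0/H)\|F\|\|G\|$. ∎

## 3. Continued fractions

### 3.1. Elementary estimates

For $x\in I$, write $x_j=T^jx$ and $\rho_j=|x_0\cdots x_{j-1}|^{-1}$. Thus $\rho_0=1$, and $\rho_{\ell+1}=\infty$ for rational $x$. Define
$$\eta(x)=c([1/x])+\mu\log|x|,\qquad Z_{i,j}(x)=\sum_{i\le k<j}\eta(x_k).$$
If $x\in\Sigma_q$, the denominator of $x_j$ has modulus $|q|/\rho_j$, and
$$Z(x):=Z_{0,\ell}(x)=S(x)-\mu\log|q|.$$
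In all six cases there is $R<1$ with $|x_jx_{j+1}|\le R$. Therefore
$$j-i\ll1+\log(\rho_j/\rho_i),\qquad |Z_{i,j}|\ll1+\log(\rho_j/\rho_i).\tag{7}$$

Let $p_j/q_j$ be the convergents, starting from $(p_{-1},q_{-1})=(1,0)$ and $(p_0,q_0)=(0,1)$. Put $\theta_j=q_jx-p_j$. The usual recurrences give
$$\theta_j=(-1)^jx_0\cdots x_j,\qquad q_j\theta_{j-1}-q_{j-1}\theta_j=(-1)^{j+1}.\tag{8}$$
Dividing by $\theta_j\theta_{j-1}$ and telescoping gives $|q_j|\rho_{j+1}\le\sum_{i\le j}\rho_i\rho_{i+1}$ for $j<\ell$. Also $|q_\ell|=\rho_\ell$. With $\kappa=1/(1-R)$, it follows that
$$|q_j|\le\kappa\rho_j,\qquad |q_j\theta_j|\le\kappa|x_j|.\tag{9}$$

If $x$ and $x'$ have the same first $n$ digits, then
$$|x-x'|=\frac{|x_n-x_n'|}{\rho_n(x)\rho_n(x')},\qquad \rho_j(x)\asymp\rho_j(x')\quad(j\le n).\tag{10}$$
For the second assertion, use $x_j/x_j'=1+x_j(x_{j+1}'-x_{j+1})$. The differences decay geometrically in $n-j$ by the first assertion.

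**Lemma 7 (Legendre criterion).** *If $P,Q\in\mathcal O$ are coprime, $Q\ne0$ and $|Q(Qx-P)|<1/(4\kappa)$, then $(P,Q)$ is a unit multiple of some $(p_j,q_j)$.*

*Proof.* Choose $j$ with $\rho_j\le2|Q|<\rho_{j+1}$. The element $Pq_j-Qp_j=Q\theta_j-q_j(Qx-P)$ of $\mathcal O$ has modulus less than $\frac12+\frac12$, so it is zero. ∎

### 3.2. The transfer operator

Put
$$\mathcal L_{\zeta,w}f(y)=\sum_{x\in I\setminus\{0\},\ Tx=y}|x|^{2D+\zeta}e^{w\eta(x)}f(x),\qquad \mathcal L=\mathcal L_{0,0}.$$
We quote two facts.

**(A)** There is a finite set $Y\subset I$ containing $0$ such that every word of length $n$ that begins some expansion also begins the expansion of a point $y$ with $T^ny\in Y$.

**(B)** Near $(0,0)$, the operators $\mathcal L_{\zeta,w}$ form an analytic family on a Banach space of functions on $I$. This space contains the constants, and its norm dominates the supremum norm. The operator $\mathcal L$ has the simple eigenvalue $1$, with eigenfunction $\psi\asymp1$, and the rest of its spectrum lies in a smaller disc.

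For imaginary $K$, (A) follows by choosing a point in each cell of the Markov partition of [KLL, §3], which is based on [ENN]. Fact (B) is [KLL, Theorem D(1) and §4], after a linear change of parameters and restriction to the half-open cell. The lower bound for $\psi$ is uniform because $\psi(y)\ge|y+\alpha|^{-4}\psi(1/(y+\alpha))$, and we can choose a large $\alpha$ with $1/(\bar I+\alpha)$ inside one open cell.

For $\mathbb Q$, take $Y=\{0,\frac12\}$. Fact (B) is in [BV, §2] for $C^1[0,1]$. We allow functions an arbitrary value at $0$. This does not change the nonzero spectrum, since $\mathcal L_{\zeta,w}f$ does not depend on $f(0)$.

Perturbation theory gives
$$\mathcal L_{\zeta,w}^n=\lambda(\zeta,w)^n\Pi_{\zeta,w}+O(\vartheta^n),\tag{11}$$
with $\vartheta<1$ and with $\lambda,\Pi$ analytic. Since $\int\mathcal Lf=\int f$, we have $\lambda_\zeta(0,0)=-\chi$ and $\lambda_w(0,0)=\int\eta\psi=0$.

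Let $Y_n$ be the set of $y\in I$ that have at least $n$ digits and satisfy $T^ny\in Y$. For small real $w$ and $i\le j\le n$, positivity and (11) give
$$\sum_{y\in Y_n}\rho_n(y)^{-2D}e^{wZ_{i,j}(y)}=\sum_{y_*\in Y}\mathcal L^{n-j}\mathcal L_{0,w}^{j-i}\mathcal L^i1(y_*)\ll e^{O(w^2(j-i))}.\tag{12}$$

Call $x\ne0$ a *marker* if $|x|\le1/(8\kappa^2)$. Let $\mathcal L^\flat$ be $\mathcal L$ with the markers omitted from the sum. For a fixed large integer $\alpha$, every $y\in I$ has the marker $1/(y+\alpha)$ as a preimage. Hence $\mathcal L^\flat\psi\le\vartheta_1\psi$ for some $\vartheta_1<1$, and
$$\|\mathcal L^n(\mathcal L^\flat)^J1\|_\infty\ll\vartheta_1^J\qquad(n,J\ge0).\tag{13}$$

**Lemma 8.** *The number $\sigma^2=\lambda_{ww}(0,0)/\chi$ is positive.*

*Proof.* Let $\psi_w=\Pi_{0,w}\psi$. The function $g=\psi^{-1}\partial_w\psi_w|_{w=0}$ is bounded. Differentiating the eigenvalue equation gives $\mathcal L((\eta+g)\psi)=g\psi$. Differentiating twice and integrating gives
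$$\lambda_{ww}(0,0)=\int(\eta^2+2\eta g)\psi=\int(\eta+g-g\circ T)^2\psi.$$
Suppose this vanishes. Then the sums $Z_{0,n}$ are bounded almost everywhere, uniformly in $n$.

Take distinct large positive integers $\alpha,\beta$. Every word in $\alpha,\beta$ begins the expansions of a set of positive measure. Put $M_\alpha=\left(\begin{smallmatrix}0&1\\1&\alpha\end{smallmatrix}\right)$, and write $\varrho$ for the spectral radius. The words $\alpha^n$, $\beta^n$ and $(\alpha\beta)^n$ give, as $n\to\infty$,
$$c(\alpha)=\mu\log\varrho(M_\alpha),\quad c(\beta)=\mu\log\varrho(M_\beta),\quad c(\alpha)+c(\beta)=\mu\log\varrho(M_\alpha M_\beta).$$
But $M_\alpha$ and $M_\beta$ are symmetric with different dominant eigenvectors, so $\varrho(M_\alpha M_\beta)<\varrho(M_\alpha)\varrho(M_\beta)$. This contradicts $\mu\ne0$. ∎

## 4. The two halves of an expansion

Let $L$ be large. Call $q$ *admissible* if $\big|\log|q|-L\big|\le\log^2L$. Let $J$ be an integer with $\log^2L\le J\le L$, and put
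$$\epsilon=L^{-10},\qquad \Delta=C_0\sqrt{J\log L},$$
where $C_0$ is a large constant. For $x\in\Sigma_q$, let $m=m(x)$ be the last index with $\rho_m^2\le|q|$. Put $Z^-=Z_{0,m}$ and $Z^+=Z_{m+1,\ell}$. Call $x$ *good* if the following hold.

- **(G1)** $|x_j|\ge\epsilon$ for all $j<\ell$.
- **(G2)** $|Z_{i,j}|\le\Delta$ whenever $0\le j-i\le J$ and either $j\le m$ or $i>m$.
- **(G3)** If $m<i\le\ell-J$, then one of $x_i,\dots,x_{i+J-1}$ is a marker.
- **(G4)** $\operatorname{dist}(x_j,\partial I)\ge\epsilon$ whenever $\rho_j^2\le\epsilon|q|$.
- **(G5)** $x_j\notin\partial I$ whenever $j>m$ and the denominator of $x_j$ has modulus at least $1/\epsilon$.

**Lemma 9.** *For admissible $q$, $\mathbb P_q(x\text{ is not good})\ll L^{-3}$.*

*Proof.* We use $Nq/\varphi(q)\ll L$, $\ell\ll L$, and two counting estimates.

First, let $y\in Y_n$, and let $\mathcal B$ be a ball of radius $b\le1$, with $\rho_n(y)^2\ll b|q|$. By (10), the points $x$ that share their first $n$ digits with $y$ and have $x_n\in\mathcal B$ lie in a set of diameter $O(b\rho_n(y)^{-2})$. Counting points of $q^{-1}\mathcal O$ gives
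$$\mathbb P_q(x\text{ shares its first }n\text{ digits with }y,\ x_n\in\mathcal B)\ll L\,b^D\rho_n(y)^{-2D}.\tag{14}$$

Second, let $y\in I\cap K$ have denominator $r$, with $|r|^2\le|q|$. Then
$$\mathbb P_q(x_j=y\text{ for some }j)\ll L|r|^{-2D}=L\rho_{\ell(y)}(y)^{-2D}.\tag{15}$$
To see this, write $x=a/q$ and $r_i=q\theta_i$. The coprime pair $(r_{j-1},r_j)$ is determined by $y=-r_j/r_{j-1}$ up to a unit. By (8), $q_jr_{j-1}-q_{j-1}r_j=\pm q$, so $q_{j-1}$ lies in one of $O(1)$ classes modulo $r$. By (9), $|q_{j-1}|\le\kappa|q|/|r|$. This leaves $O(Nq\,|r|^{-2D})$ choices for the coprime pair $(q_{j-1},q_j)$. Each determines $a$, through the congruences $q_ia\equiv r_i\pmod q$.

*(G1).* If (G1) fails, then (9) gives nonzero $Q,r\in\mathcal O$ with $Qa\equiv r\pmod q$ and $|Qr|\le\kappa\epsilon|q|$. The divisor $g=\gcd(Q,q)$ divides $r$. For each $g$ there are $O(\epsilon L\,Nq/Ng^2)$ pairs $(Q,r)$, and each allows at most $Ng$ values of $a$. Since $\sum_{g\mid q}1/Ng\ll L$, the probability is $O(\epsilon L^3)$.

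*(G2).* If $j\le m$, use (A), (10) and (14) with $b=1$. If $i>m$, use (15) with $y=x_i$. The probability of failure is
$$\ll L\sum_{i\le j\le n\ll L}\ \sum_{\substack{y\in Y_n\\|Z_{i,j}(y)|>\Delta/2}}\rho_n(y)^{-2D},$$
where $j-i\le J$. By (12) with $w=\pm\sqrt{(\log L)/J}$, this is at most $L^{O(1)-C_0/2}$.

*(G3).* By (15) and (13), the probability of failure is $O(L^2\vartheta_1^J)$.

*(G4).* Cover the $\epsilon$-neighbourhood of $\partial I$ by $O(\epsilon^{1-D})$ balls of radius $\epsilon$. By (14), and (12) with $w=0$, the probability of failure is $O(\epsilon L^2)$.

*(G5).* This is automatic over $\mathbb Q$. Otherwise, $O(|r|)$ fractions with denominator $r$ lie on $\partial I$. By (15), the probability of failure is $\ll L\sum_{|r|\ge1/\epsilon}|r|^{-3}\ll\epsilon L$. ∎

For $x=a/q\in\Sigma_q$, put $x^*=\bar a/q$, a point of the torus $\mathbb T=(K\otimes\mathbb R)/\mathcal O$.

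**Lemma 10.** *Take $J=\lfloor L^{0.989}\rfloor$ and $\delta=e^{J-L}$. Let $q,q'$ be admissible, and let $x=a/q$ and $x'=a'/q'$ be good.*

*(a) If $\operatorname{dist}_{\mathbb T}(x,x')\le\delta$, then $Z^-(x)-Z^-(x')\ll\Delta$.*

*(b) If $\operatorname{dist}_{\mathbb T}(x^*,x'^*)\le\delta$, then $Z^+(x)-Z^+(x')\ll\Delta$.*

*Proof.* Primed quantities refer to $x'$. By (7) and (G2), a stretch $[i,j]$ within either half of a good expansion satisfies
$$Z_{i,j}\ll\Delta\quad\text{if }\log(\rho_j/\rho_i)\ll J.\tag{16}$$

(a) By (G4) at index $0$, we have $|x-x'|\le\delta$. Let $j$ be the last index with $\rho_j^2\delta\le\epsilon^2$. For $i\le j$, put
$$M_i(z)=-\frac{q_iz-p_i}{q_{i-1}z-p_{i-1}}.$$
Then $M_i(x)=x_i$ and $M_i=1/M_{i-1}-\alpha_i$. By (8) and (9), the denominator has modulus $1/\rho_i$ at $x$ and at least $1/(2\rho_i)$ at $x'$. Hence
$$|M_i(x')-x_i|\le2\delta\rho_i^2<\epsilon.$$
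By (G4), $M_i(x')\in I$. Inductively, $x$ and $x'$ have the same first $j$ digits. So $Z_{0,j}(x)-Z_{0,j}(x')=O(1)$ by (10).

By (G1) and (10), $\epsilon^4/\delta\ll\rho_j^2\asymp\rho_j'^2\ll\epsilon^2/\delta$. Thus $j\le m$ and $j\le m'$, and (16) applies to the rest of each first half.

(b) *Choosing a marker.* Put $r_k=q\theta_k$, so $|r_k|=|q|/\rho_{k+1}$. Let $i$ be the first index with $|r_i|^2\delta\le\epsilon^2$. By (G1), we have $i>m$, $|r_i|\ge\epsilon^2\delta^{-1/2}$ and $\ell-i\gg L/\log L$. In particular $i\le\ell-J$. Let $j\ge i$ be the first index for which $x_j$ is a marker. By (G3), $j<i+J$. The points $x_i,\dots,x_{j-1}$ are not markers, so with (G1) we get
$$e^{L/2-O(J)}\le|r_j|\le\epsilon\delta^{-1/2}.\tag{17}$$

*Finding the same remainder in the expansion of $x'$.* Choose representatives $\bar a,\bar a'\in\mathcal O$ with $|\bar a/q-\bar a'/q'|\le\delta$. Write $a\bar a-bq=1$, and put $s_k=bq_k-\bar ap_k$. Then
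$$\binom{r_k}{s_k}=\begin{pmatrix}a&-q\\b&-\bar a\end{pmatrix}\binom{q_k}{p_k},\qquad q_k=\bar ar_k-qs_k.$$
The matrix has determinant $-1$. From (8), $r_ks_{k+1}-r_{k+1}s_k=(-1)^{k+1}$. Hence
$$x_{k+1}\equiv(-1)^{k+1}\bar s_k/r_k\pmod{\mathcal O},\tag{18}$$
where $\bar s_k$ is the inverse of $s_k$ modulo $r_k$.

Let $(Q,P)$ be the preimage of $(r_j,s_j)$ under the corresponding matrix for $x'$. Then $P,Q$ are coprime and $a'Q-q'P=r_j$. Also $Q\ne0$, because $0<|r_j|<|q'|$. We have
$$Q(Qx'-P)=r_j\Big(r_j\frac{\bar a'}{q'}-s_j\Big),\qquad q_j\theta_j=r_j\Big(r_j\frac{\bar a}{q}-s_j\Big).\tag{19}$$
These two numbers differ by at most $\epsilon^2$. The second has modulus at most $1/(8\kappa)$, by (9). By Lemma 7, $(Q,P)=u(q'_{j'},p'_{j'})$ for some index $j'$ and unit $u$. Therefore $(r_j,s_j)=u(r'_{j'},s'_{j'})$. Put $y=x_{j+1}$ and $y'=x'_{j'+1}$. By (18),
$$y'\equiv u_0y\pmod{\mathcal O},\qquad u_0=(-1)^{j-j'}u^2.$$
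By (17), $j\ge m$ and $j'\ge m'$. By (16) and (17),
$$Z^+(x)=Z(y)+O(\Delta),\qquad Z^+(x')=Z(y')+O(\Delta).$$

*Comparing the tails over $\mathbb Q$.* Here $q_j\theta_j$ has sign $(-1)^j$ and modulus at least $x_j/2\ge\epsilon/2$. So the two numbers in (19) have the same sign. The first equals $q'_{j'}\theta'_{j'}$, so $j\equiv j'\pmod2$. Thus $u_0=1$ and $y'=y$.

*Comparing the tails over an imaginary field.* The interior of $I$ is invariant under units. So, as long as the iterates of $y$ stay in the interior, we have $T^ky'=u_0^{(-1)^k}T^ky$. Corresponding digits differ by the factors $u_0^{\pm1}$, and so have the same cost. By (G5), this continues up to the last iterate whose denominator has modulus at least $1/\epsilon$. By (G1), that modulus is at most $\epsilon^{-2}$. Now (7) gives $Z(y)-Z(y')\ll\log L\ll\Delta$. ∎

## 5. An averaged central limit theorem

To identify the limit, we need one average over $q$ for which the law is Gaussian. A smooth average over $\log|q|$ requires only (B), and it allows unbounded costs.

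Put $b=\log L$. Give each $x\in I\cap K$, with denominator $q$, the weight
$$W(x)=|q|^{-2D}\exp\Big(-\frac{(\log|q|-L)^2}{2b^2}\Big).$$
Let $\mathbb P_*$ be the probability measure proportional to $W$. It is a mixture of the measures $\mathbb P_q$.

**Lemma 11.** *Uniformly in $y$,*
$$\mathbb P_*(Z\le y\sigma\sqrt L)=\Phi(y)+O(L^{-1/2}).$$
*Non-admissible denominators have total $\mathbb P_*$-mass $O(L^{-3})$.*

*Proof.* For $\Re\zeta>0$ and imaginary $w$, put
$$\mathcal D(\zeta,w)=\sum_{x\in I\cap K}|q|^{-2D-\zeta}e^{wZ(x)}=\sum_{n\ge0}\mathcal L_{\zeta,w}^n1(0).$$
The series converges absolutely, and it is $O(L)$ on the line $\Re\zeta=1/L$. By (11) and the implicit function theorem, near $(0,0)$ it continues as
$$\mathcal D(\zeta,w)=\frac{E(\zeta,w)}{\zeta-\zeta(w)},\qquad \zeta(w)=\tfrac12\sigma^2w^2+O(w^3).$$
Here $E$ is analytic and $E(0,0)=\psi(0)\operatorname{vol}(I)/\chi>0$.

Fourier inversion for the Gaussian gives
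$$\sum_xW(x)e^{i\tau Z(x)}=\frac{b}{i\sqrt{2\pi}}\int_{\Re\zeta=1/L}\mathcal D(\zeta,i\tau)\,e^{L\zeta+b^2\zeta^2/2}\,d\zeta.$$
Fix a small $t_0>0$. Then fix a small $\tau_0>0$ such that $|\zeta(i\tau)|<t_0/4$ and $\Re\zeta(i\tau)\le0$ for $|\tau|\le\tau_0$. Move the segment $|\Im\zeta|\le t_0$ to $\Re\zeta=-t_0/2$. The infinite tails and the horizontal sides contribute $O(bLe^{-b^2t_0^2/4})$. The new vertical side contributes $O(e^{-t_0L/4})$. Hence
$$\sum_xW(x)e^{i\tau Z(x)}=\sqrt{2\pi}\,b\,E(\zeta(i\tau),i\tau)\,e^{L\zeta(i\tau)+b^2\zeta(i\tau)^2/2}+O(L^{-10}).$$

At $\tau=0$, this shows that the total weight is $\asymp b$. Since $\sum_{X\le|q|<2X}\varphi(q)|q|^{-2D}\ll1$, the second assertion follows.

Dividing by the total weight, and decreasing $\tau_0$ if necessary, we get
$$\big|\mathbb E_*e^{i\tau Z}-e^{-\sigma^2L\tau^2/2}\big|\ll(|\tau|+L|\tau|^3)e^{-\sigma^2L\tau^2/4}+L^{-10}\qquad(|\tau|\le\tau_0).$$
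By (7), the left side is also $O(L|\tau|)$. Use this second bound for $|\tau|\le L^{-2}$. Esseen's smoothing inequality now gives the first assertion. ∎

## 6. Proof of Theorem 1

Let $L$ be large, and take $J$ and $\delta$ as in Lemma 10. Divide $\mathbb T$ by a regular grid into half-open boxes of diameter at most $\delta$ and side $\asymp\delta$.

Define integer-valued functions $A,B$ on $\mathbb T$, constant on boxes, as follows. If a box contains a good fraction $x$ with an admissible denominator, choose one and put $A=\lfloor Z^-(x)\rfloor$ on that box. If a box contains $x^*$ for such a fraction $x$, choose one and put $B=\lfloor Z^+(x)\rfloor$ on it. All other values are $0$.

The functions $A$ and $B$ are $O(L)$ and do not depend on $q$. By (G1) and Lemmas 9 and 10, for every admissible $q$,
$$Z(x)=A(x)+B(x^*)+O(\Delta)\tag{20}$$
outside a set of $\mathbb P_q$-measure $O(L^{-3})$.

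Fix integers $k,l$. Let $F(a)$ and $G(a)$ be the indicators of $A(a/q)=k$ and $B(a/q)=l$. Put $H=\lceil\exp((\log Nq)^{0.988})\rceil$, so that $H/(|q|\delta)\le e^{-J/2}$.

The proportion of residues $a$ with $a/q$ within $O(H/|q|)$ of the boundary of a box is $O(e^{-J/2})$. For all other residues, $F_H(a)=F(a)$ and $G_H(a)=G(a)$. Also, up to $O(e^{-J/2})$, the means $\mathbb EF$ and $\mathbb EG$ equal the normalised Haar measures of $\{A=k\}$ and $\{B=l\}$. Theorem 2 therefore gives
$$\mathbb P_q\big(A(x)=k,\ B(x^*)=l\big)=\operatorname{meas}(A=k)\operatorname{meas}(B=l)+O(L^{-10}).$$

Let $\Psi$ be the distribution function of $A(z)+B(z')$, where $z,z'$ are independent and uniform on $\mathbb T$. Sum over the $O(L^2)$ pairs $(k,l)$ and use (20). For every admissible $q$ and every real $y$,
$$\Psi(y-C\Delta)-O(L^{-3})\le\mathbb P_q(Z\le y)\le\Psi(y+C\Delta)+O(L^{-3}).$$
By the second assertion of Lemma 11, the mixture $\mathbb P_*$ satisfies the same inequalities. Hence
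$$\mathbb P_*(Z\le y-2C\Delta)-O(L^{-3})\le\mathbb P_q(Z\le y)\le\mathbb P_*(Z\le y+2C\Delta)+O(L^{-3}).$$

Given a large $q$, take $L=\log|q|$. The first assertion of Lemma 11 yields
$$\sup_y\big|\mathbb P_q(Z\le y\sigma\sqrt L)-\Phi(y)\big|\ll\frac{\Delta}{\sqrt L}\ll L^{-0.0055}\sqrt{\log L}.\tag{21}$$
This proves the Gaussian law.

For the moments, apply Lemma 9 with $J=\lfloor L\rfloor$. By (G1) and (G2), $|Z|\ll\sqrt{L\log L}$ outside a set of measure $O(L^{-3})$. By (7), $|Z|\ll L$ everywhere. Integrate (21) against $1$ and against $|y|$ over $|y|\le C\sqrt{\log L}$, with $C$ large. This gives
$$\mathbb E_qZ\ll L^{1/2-0.0055}\log L,\qquad \mathbb E_qZ^2=\sigma^2L+O\big(L^{1-0.0055}\log^{3/2}L\big).$$
The formulas for the mean and the variance follow. ∎
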